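# Optimal Error Estimates in the Stochastic Homogenization of Convex Fully Nonlinear Elliptic Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove optimal error estimates for the discounted cell problem of a convex, uniformly elliptic operator $F$ in a random medium built from independent variables. For the discount $\varepsilon^2$, the error is of order $\varepsilon^{d/2}$ if $d=2,3$, of order $\varepsilon^2|\log\varepsilon|^{1/2}$ if $d=4$, and of order $\varepsilon^2$ if $d\ge5$. In the last case, stationary correctors exist. If $F$ has a Lipschitz derivative, these results hold for every macroscopic Hessian. For nonsmooth Bellman operators, they hold on every level surface of the effective operator outside a subset of Hausdorff codimension at least one. The proof uses pointwise convexity to amplify the difference of two solutions until nonlinear homogenization can resolve it.

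## 1. Introduction and summary of results

On large scales, a uniformly elliptic equation $F(D^2u,x)=0$ with random coefficients behaves like a deterministic equation $\bar F(D^2u)=0$. The value of $\bar F$ at a symmetric matrix $M$ is the limit of $\varepsilon^2\phi^M_\varepsilon$ for $\varepsilon\to0$, where $\phi^M_\varepsilon$ is the bounded solution of the cell problem
$$
\varepsilon^2\phi-F(M+D^2\phi,x)=0\quad\text{in }\mathbb R^d. \tag{CP}
$$
For a Bellman operator, $\phi^M_\varepsilon$ is the discounted value function of a controlled diffusion in a random environment. The speed of this convergence is the basic quantity of the quantitative theory.

Homogenization was proved in [16] for linear and in [9] for nonlinear equations. Caffarelli and Souganidis [8] obtained a subalgebraic rate. Armstrong and Smart [5] obtained an algebraic one, with a small exponent that depends on the ellipticity. For *linear* equations, Armstrong and Lin [4] showed that the true order is, up to a logarithm for $d=2$,
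$$
\mathcal E(\varepsilon):=\begin{cases}\varepsilon^{d/2}, & d=2,3,\\ \varepsilon^2|\log\varepsilon|^{1/2}, & d=4,\\ \varepsilon^2, & d\ge5,\end{cases}
$$
and they constructed stationary correctors for $d\ge5$; see also [2, 15]. To our knowledge, the rate of [5] has remained the best one for nonlinear equations, even for smooth convex $F$.

The obstruction lies in the linearization. Sharp estimates require a bound on the response of the solution to a local change of the medium. This response solves a linear equation whose coefficients depend on the Hessian of the solution. They therefore depend on the whole environment and, for Bellman operators, are discontinuous. In divergence form, the corresponding difficulty has been overcome [3, 13] by energy estimates that are not available here.

We prove that the order $\mathcal E(\varepsilon)$ persists for convex nonlinear equations. Our starting point is an observation of Christof and Wachsmuth [11, Lemma 2.8 and proof of Theorem 2.12] on obstacle problems: if a solution operator is pointwise convex, then the one-sided inequalities at the two ends of a segment enclose the difference of two solutions, and no smoothness is needed to control it. We use these inequalities in extrapolated form. If $\phi$ and $\phi'$ are solutions, then $\phi+t(\phi-\phi')$ and $\phi'+t(\phi'-\phi)$ are subsolutions for *every* $t\ge0$. On each length scale, we choose $t$ so that the amplified difference is much larger than the error of [5] but still a small perturbation for $\bar F$. The difference then behaves like a subharmonic function, however small it is.

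The paper proceeds as follows.

Section 2 fixes the setting and recalls the result of [5]. Section 3 shows that $\phi^M_\varepsilon$ is nearly affine on all intermediate scales.

Section 4 contains the amplification argument and the main result, Theorem 4.4. It states that $\varepsilon^2\phi^M_\varepsilon-\bar F(M)$ is of order $\mathcal E(\varepsilon)$ whenever $M$ is *regular*, i.e., whenever the level surface of $\bar F$ is pointwise $C^{1,\gamma}$ at $M$.

Section 5 verifies this condition. In general, it holds on each level surface outside a subset of codimension one (Theorem 5.1). If $F$ has a Lipschitz derivative, it holds for every $M$ (Theorem 5.4).

Section 6 constructs stationary correctors, shows that the order cannot be improved, and lists what remains open.

Several parts of the argument follow earlier work. The combination of a sensitivity estimate with a concentration inequality is due to Gloria and Otto [14] and, in nondivergence form, to [4]. Section 3 adapts the perturbed test function method [8, 12] and the regularity iteration of [4, 6], and we claim no novelty for it. Lemma 2.5 and the ergodic argument in Lemma 5.2 are variants of arguments in [16]. Conditions on the level sets of an effective operator have been used to construct correctors for Hamilton–Jacobi equations in [10]. The new ingredients are the amplification in Lemmas 4.2 and 5.3 and its consequences.

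### 1.1. Remarks on the notation

Let $\mathbb S$ be the space of symmetric $d\times d$ matrices with the product $A:B=\operatorname{tr}(AB)$ and the norm $|\cdot|$. We put $\Box:=[0,1]^d$. A matrix field $b$ is *admissible* if $I\le b\le\Lambda I$. A random field $g$ is *stationary* if $g(x+z,\omega)=g(x,\tau_z\omega)$ for all $z\in\mathbb Z^d$, where $\tau_z$ is the shift. We write $\|\cdot\|_p$ for the norm of $L^p(\mathbb P)$ and set
$$
\|g\|_*:=\Big(\mathbb E\int_\Box|g|^d\,dx\Big)^{1/d},\qquad \operatorname{exc}(u,r):=r^{-2}\inf_{l\text{ affine}}\ \sup_{B_r}|u-l|.
$$

## 2. Pointwise convexity and a suboptimal rate

**Assumption 2.1 (Standing assumptions).** Let $d\ge2$, $\Lambda\ge1$, and $R_0\ge\sqrt d$. The environment $\omega=(\omega_z)_{z\in\mathbb Z^d}$ consists of i.i.d. random variables. The measurable function $F=F(N,x,\omega)$ has the following properties for all $N,P\in\mathbb S$ with $P\ge0$ and all $x,y\in\mathbb R^d$:

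1. $\operatorname{tr}P\le F(N+P,x)-F(N,x)\le\Lambda\operatorname{tr}P$.
2. $F(\cdot,x)$ is convex.
3. $|F(0,x)|\le\Lambda$ and $|F(N,x)-F(N,y)|\le\Lambda(1+|N|)|x-y|$.
4. $F(N,\cdot)$ is stationary, and $F(\cdot,x)$ depends only on the $\omega_z$ with $|z-x|\le R_0$.

The model case is $F(N,x)=\sup_\nu\{A_\nu(x):N+f_\nu(x)\}$ with admissible $A_\nu$ and with $A_\nu,f_\nu$ uniformly bounded and Lipschitz.

We fix $K\ge2$ and $M\in\mathbb S$ with $|M|\le K-1$, and we let $\varepsilon\in(0,1/2]$. Constants $C,c>0$ depend on $d,\Lambda,R_0,K$. From Section 4 on, they may also depend on $\bar F$ and $M$. They never depend on $\varepsilon$ or $\omega$.

By ellipticity, $F(D^2u,x)-F(D^2u',x)=b:D^2(u-u')$ for some admissible $b$. The letter $b$ denotes any such field.

We use three classical estimates [7, Chapters 3, 4, 6, 8], with a common exponent $\sigma=\sigma(d,\Lambda)\in(0,1/2]$. For $u\in C^2(B_R)\cap C(\bar B_R)$ and $0<\rho\le R$, the Alexandrov–Bakelman–Pucci and Krylov–Safonov estimates read
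$$
\sup_{B_R}u\le\sup_{\partial B_R}u+CR\,\|(b:D^2u)^-\|_{L^d(B_R)}, \tag{ABP}
$$
$$
\operatorname*{osc}_{B_\rho}u\le C(\rho/R)^\sigma\Big(\sup_{B_R}|u|+R\,\|b:D^2u\|_{L^d(B_R)}\Big). \tag{KS}
$$
If $F(N+D^2u,x)=f$ in $B_1(y)$ with $|N|\le K+4d$, then the Evans–Krylov estimate gives
$$
\|D^2u\|_{C^\sigma(B_{1/2}(y))}\le C\Big(1+\sup_{B_1(y)}|u|+\|f\|_{C^\sigma(B_1(y))}\Big). \tag{EK}
$$
In particular, the solutions of all equations below are classical in the interior.

With $c_0:=1/(2d\Lambda)$, we have the barrier
$$
\Theta(x):=1+c_0\varepsilon^2|x|^2,\qquad \varepsilon^2\Theta-b:D^2\Theta\ge0. \tag{2.1}
$$
It yields the comparison principle for bounded sub- and supersolutions of (CP). Thus (CP) has a unique bounded solution, which is stationary. For $|N|,|N'|\le K$, comparison gives
$$
|\varepsilon^2\phi^N_\varepsilon|\le C,\qquad |\varepsilon^2(\phi^N_\varepsilon-\phi^{N'}_\varepsilon)|\le C|N-N'|. \tag{2.2}
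$$
By (KS) on balls of radius $1/\varepsilon$, the same bounds hold for the $C^\sigma$-norms on unit balls.

**Lemma 2.2 (Pointwise convexity).** *The map $N\mapsto\phi^N_\varepsilon(x)$ is convex for every $x$. Moreover, for all $N,N'\in\mathbb S$ and $t\ge0$,*
$$
F\big(N+t(N-N'),x\big)\ge F(N,x)+t\big(F(N,x)-F(N',x)\big). \tag{2.3}
$$

*Proof.* A convex combination of two solutions of (CP) is a supersolution for the corresponding combination of the matrices. This gives the first claim. For (2.3), write $N$ as a convex combination of $N+t(N-N')$ and $N'$. ∎

The only result from homogenization theory that we need is the following special case of [5, Theorem 1.1], for quadratic data on a ball.

**Theorem 2.3 (Armstrong–Smart).** *There are a deterministic operator $\bar F$ with property 1 of Assumption 2.1, an exponent $\beta_0\in(0,1]$, and a constant $C$ with the following property. For $|N|\le K+4d$, $y\in\mathbb Z^d$, and $s\ge1$, the solution $v=v_{N,y,s}$ of*
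$$
F(N+D^2v,x)=\bar F(N)\ \text{ in }B_s(y),\qquad v=0\ \text{ on }\partial B_s(y),
$$
*satisfies $\mathbb P[\sup|v|>Cs^{2-\beta_0}]\le Ce^{-s}$.*

We put $\beta:=\frac12\min\{\beta_0,\sigma\}$ and $\alpha:=\beta/6$.

**Lemma 2.4 (Minimal scale).** *There is a random variable $\mathcal X\ge4R_0$ with $\|\mathcal X\|_p\le Cp^2$ for all $p\ge1$ such that, almost surely,*

*(i) $\sup|v_{N,y,s}|\le Cs^{2-\beta_0}$ for all integers $s\ge\mathcal X^{1/2}$, all $y\in\mathbb Z^d\cap B_{s^3}$, and all $|N|\le K+4d$;*

*(ii) $|\varepsilon^2\phi^N_\varepsilon-\bar F(N)|\le C\varepsilon^\beta$ in $B_{1/\varepsilon}$ whenever $|N|\le K$ and $1/\varepsilon\ge\mathcal X$.*

*In particular, $\|\varepsilon^2\phi^N_\varepsilon-\bar F(N)\|_*\le C\varepsilon^\beta$ for $|N|\le K$, and $\bar F$ is convex.*

*Proof.* The maximum principle gives $|v_{N,y,s}-v_{N',y,s}|\le Cs^2|N-N'|$. Hence it suffices to check (i) on a net of matrices of mesh $1/s$. For fixed $s$, the estimate in (i) thus fails with probability at most $Cs^Ce^{-s}$. Define $\mathcal X^{1/2}$ as one plus the largest $s$ for which it fails, and increase $\mathcal X$ to $4R_0$ if necessary.

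For (ii), let $R:=\lceil\varepsilon^{-1-\beta_0/4}\rceil$ and $v:=v_{N,0,R}$. The function $u:=\phi^N_\varepsilon-\varepsilon^{-2}\bar F(N)-v$ solves $\varepsilon^2u-b:D^2u=-\varepsilon^2v$ in $B_R$, and $|u|\le C\varepsilon^{-2}$ on $\partial B_R$. By (2.1),
$$
|u|\le\sup|v|+C\varepsilon^{-2}(1+c_0\varepsilon^2R^2)^{-1}\Theta.
$$
In $B_{1/\varepsilon}$, this gives $\varepsilon^2(|u|+|v|)\le C\varepsilon^2R^{2-\beta_0}+C(\varepsilon R)^{-2}\le C\varepsilon^{\beta_0/2}$, which implies (ii).

The last two claims follow from (2.2), the moments of $\mathcal X$, and Lemma 2.2. ∎

Several arguments below require a radius $r\ge\mathcal X$ to exceed a deterministic constant. We then say that $r$ is *large* and increase $\mathcal X$ accordingly. This happens finitely many times and preserves the moment bound.

**Lemma 2.5 (Stationary test functions).** *Let $u$ be a stationary $C^2$-field that is bounded by a deterministic constant, and let $\lambda\in\mathbb R$.*

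*(i) If $b:D^2u\ge\lambda-g$ for an admissible $b$ and a stationary $g\ge0$, then $\lambda\le C\|g\|_*$.*

*(ii) For $|N|\le K$, we have $\pm(\bar F(N)-\lambda)\le C\|(F(N+D^2u,\cdot)-\lambda)^\pm\|_*$.*

*Proof.* In (i), we may assume $\lambda>0$. Applying (ABP) to $u-c_0\lambda|x|^2$ gives
$$
c_0\lambda R^2\le2\sup|u|+CR\,\|g\|_{L^d(B_R)}.
$$
Take expectations, divide by $R^2$, and let $R\to\infty$. For (ii), apply (i) to $\pm(\phi^N_\mu-u)$ and let $\mu\to0$, using Lemma 2.4. ∎

## 3. Flatness on intermediate scales

For a function $u$, we write $u_r:=r^{-2}u(r\,\cdot)$. For an open set $U$, let $\partial_rU$ be the set of points of $\bar U$ within distance $r^{-1/4}$ of $\partial U$. We put $L:=5\sqrt\Lambda$.

**Lemma 3.1 (Comparison with homogenized test functions).** *Let $r\ge\mathcal X$, $|N|\le K$, and $\eta\in[0,1]$, and let $U\subset B_L$ be open. Suppose that $u\in C(r\bar U)$ and $\psi\in C^2(\bar U)$ satisfy $\|D^2\psi\|_{C^\sigma(U)}\le1$ and*
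$$
F(N+D^2u,x)\ge\bar F(N)-\eta\ \text{ in }rU,\qquad \bar F(N+D^2\psi)\le\bar F(N)+\eta\ \text{ in }U,
$$
*the first inequality in the viscosity sense. Then*
$$
\max_{\bar U}(u_r-\psi)\le\max_{\partial_rU}(u_r-\psi)+C(\eta+r^{-\beta}).
$$
*The same holds for $\psi-u_r$ if both differential inequalities and the signs of $\eta$ are reversed.*

*Proof.* Put $\Psi:=r^2\psi(\cdot/r)$, $s:=\lceil r^{1/2}\rceil$, and $\lambda:=2\eta+C_1r^{-\beta}$, with $C_1$ to be chosen. For large $r$, we have $\lambda\le3$. Let $x_0$ maximize $u-\Psi+\lambda|x|^2$ over $r\bar U$. It suffices to show that $x_0/r\in\partial_rU$.

Suppose not, and let $y\in\mathbb Z^d$ be nearest to $x_0$. For large $r$, we have $|y|<s^3$, $\bar B_s(y)\subset rU$, and $s/2\le|x-x_0|\le2s$ on $\partial B_s(y)$. Let $\Pi$ be the second-order Taylor polynomial of $\Psi-\lambda|x|^2+\frac\lambda2|x-x_0|^2$ at $x_0$. The matrix
$$
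N':=N+D^2\Pi=N+D^2\Psi(x_0)-\lambda I
$$
satisfies $|N'|\le K+4d$ and $\bar F(N')\le\bar F(N)+\eta-d\lambda<\bar F(N)-\eta$. Hence $u-\Pi-v_{N',y,s}$ has no interior maximum in $B_s(y)$, and
$$
(u-\Pi)(x_0)\le\max_{\partial B_s(y)}(u-\Pi)+Cs^{2-\beta_0}.
$$
On the other hand, the choice of $x_0$ gives
$$
u-\Pi\le(u-\Pi)(x_0)-\lambda s^2/8+Cr^{-\sigma}s^{2+\sigma}\quad\text{on }\partial B_s(y).
$$
Thus $\lambda\le Cr^{-\beta}$, which is false for large $C_1$. The second claim is proved in the same way, since convexity has not been used. ∎

**Lemma 3.2 (Replacement).** *There are $\theta,\tau\in(0,1/4)$ and $\rho\in(1/4,1/2)$ with the following property. Let $G:\mathbb S\to\mathbb R$ be convex, with property 1 of Assumption 2.1 and $G(0)=0$. Let $w\in C^2(B_1)$ satisfy $|w|\le2$ and $|b:D^2w|\le1$. Then there is a $\psi\in C^2(\bar B_\rho)$ with $G(D^2\psi)=0$ and*
$$
\|D^2\psi\|_{C^\sigma(B_\rho)}\le\tau^{-1},\qquad \operatorname{exc}(\psi,\theta)\le\tfrac14\theta^{-\alpha},\qquad |w-\psi|\le\tfrac14\theta^{2-\alpha}\ \text{ in }\bar B_\rho\setminus B_{\rho-\tau}.
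$$

*Proof.* Solve $G(D^2\psi)=0$ in $B_{1/2}$ with $\psi=w$ on the boundary. By (KS) and the global Hölder estimate [7, Section 4.3], $w$ and $\psi$ have a modulus of continuity on $\bar B_{1/2}$ that depends only on $d$ and $\Lambda$. The Evans–Krylov estimate for $G$ gives $|D^2\psi|\le C$ in $B_{1/4}$ and $\|D^2\psi\|_{C^\sigma(B_\rho)}\le C(\rho)$ for $\rho<1/2$. Choose first $\theta$ small, then $\rho$ close to $1/2$, and then $\tau$ small. ∎

**Proposition 3.3 (Flatness).** *For $|N|\le K$, we have*
$$
\operatorname{exc}(\phi^N_\varepsilon,r)\le Cr^{-\alpha}\quad\text{for }\mathcal X\le r\le1/\varepsilon,\qquad \|D^2\phi^N_\varepsilon\|_{C^\sigma(B_{2R_0})}\le C\mathcal X^2.
$$

*Proof.* Write $\phi:=\phi^N_\varepsilon$. If $1/\varepsilon\ge\mathcal X$, then Lemma 2.4(ii) gives $\operatorname{exc}(\phi,1/\varepsilon)\le\varepsilon^\alpha$. We show that $\operatorname{exc}(\phi,r)\le\delta:=r^{-\alpha}$ with $\mathcal X\le r\le1/\varepsilon$ implies $\operatorname{exc}(\phi,\theta r)\le(\theta r)^{-\alpha}$. The first estimate then follows by iteration.

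Choose an affine $l$ with $|\phi-l|\le\delta r^2$ in $B_r$, and put $v:=v_{N,0,\lceil r\rceil}$. By Lemma 2.4, the function $w:=\delta^{-1}(\phi-l-v)_r$ satisfies $|w|\le1+Cr^{\alpha-\beta}$ and $|b:D^2w|\le Cr^{\alpha-\beta}$ in $B_1$. For large $r$, Lemma 3.2 applies with $G(H):=\delta^{-1}(\bar F(N+\delta H)-\bar F(N))$ and yields a function $\psi$.

Now use both parts of Lemma 3.1 with $U=B_\rho$, $u=\phi-l$, the test function $\delta\psi$, and $\eta=Cr^{-\beta}$. This gives
$$
|(\phi-l)_r-\delta\psi|\le\tfrac14\delta\theta^{2-\alpha}+Cr^{-\beta}\quad\text{in }B_\rho.
$$
Hence $\operatorname{exc}(\phi,\theta r)\le\frac12\delta\theta^{-\alpha}+Cr^{-\beta}\le(\theta r)^{-\alpha}$ for large $r$.

In particular, $\operatorname{exc}(\phi,\mathcal X)\le C$. By (2.2), this also holds if $\mathcal X>1/\varepsilon$. The second estimate follows from (EK), applied to $\phi$ minus an affine function. ∎

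## 4. Optimal estimates at regular matrices

**Definition 4.1 (Regular matrix).** We call $M$ *regular* if there are a subgradient $a$ of $\bar F$ at $M$, an exponent $\gamma\in(0,1]$, and a constant $C_M$ such that
$$
\bar F(M+H)\le\bar F(M)+C_M|H|^{1+\gamma}\quad\text{for all }|H|\le1\text{ with }a:H=0.
$$

In this section, $M$ is regular and $\phi:=\phi^M_\varepsilon$. Ellipticity implies $I\le a\le\Lambda I$. Therefore the norm $|x|_a:=(x\cdot a^{-1}x)^{1/2}$ satisfies $\Lambda^{-1/2}|x|\le|x|_a\le|x|$.

Let $\omega'$ arise from $\omega$ by replacing $\omega_0$ with an independent copy. Primes denote the objects that belong to $\omega'$. We put
$$
Y:=\max\{\mathcal X,\mathcal X'\},\qquad w:=\phi-\phi',\qquad m(r):=\sup\{w^+(x):|x|_a\ge r\}.
$$
With $h:=(F-F')(M+D^2\phi',\cdot)$, Assumption 2.1 and Proposition 3.3 give
$$
\varepsilon^2w-b:D^2w=h,\qquad |h|\le CY^2,\qquad h=0\ \text{ outside }\bar B_{R_0}. \tag{4.1}
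$$
The next lemma is the key step. Up to a summable error, it is Hadamard's three-spheres inequality for subharmonic functions.

**Lemma 4.2 (Three-spheres inequality).** *Let $q:=2^{2-d}$ and $\kappa:=\alpha\gamma/2$. For $Y\le r\le1/(L\varepsilon)$, we have*
$$
m(2r)-m(4r)\le q\,(1+Cr^{-\kappa})\,\big(m(r)-m(2r)\big).
$$

*Proof.* We may assume that $A:=m(r)-m(4r)>0$. Put
$$
U:=\{1<|x|_a<4+r^{-1/4}\}\subset B_L,\qquad \delta:=r^{-\alpha/2},\qquad t:=\delta r^2/A.
$$
By Proposition 3.3, there is an affine $l$ with $|\phi-l|\le Cr^{2-\alpha}$ in $B_{Lr}$. We amplify the difference $w$ by setting
$$
u:=\phi-l+t\,\big(w-m(4r)\big)^+ .
$$

*Step 1: $u$ is a subsolution.* In $rU$, the operators $F$ and $F'$ coincide. At a point where $w>m(4r)\ge0$, inequality (2.3) yields
$$
F(M+D^2u,x)\ge\varepsilon^2\phi+t\varepsilon^2w\ge\varepsilon^2\phi .
$$
At any other point, a function that touches $u$ from above also touches $\phi-l$ from above. By Lemma 2.4(ii), we conclude that $F(M+D^2u,x)\ge\bar F(M)-Cr^{-\beta}$ in $rU$ in the viscosity sense. This bound does not depend on the size of $t$.

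*Step 2: the test function.* Let $\Phi(s):=s^{2-d}$ for $d\ge3$ and $\Phi(s):=-\log s$ for $d=2$. Define
$$
\chi(x):=\frac{\Phi(|x|_a)-\Phi(4)}{\Phi(1)-\Phi(4)} .
$$
Then $a:D^2\chi=0$. For large $r$, we have $\|\delta D^2\chi\|_{C^\sigma(U)}\le1$, and regularity gives $\bar F(M+\delta D^2\chi)\le\bar F(M)+C\delta^{1+\gamma}$.

*Step 3: comparison.* Put $\tilde w(x):=A^{-1}(w(rx)-m(4r))^+$, so that $u_r=(\phi-l)_r+\delta\tilde w$. We have $\tilde w\le1$ in $\bar U$ and $\tilde w=0$ for $|x|_a\ge4$. Every point of $\partial_rU$ satisfies $|x|_a\le1+r^{-1/4}$ or $|x|_a\ge4$. Hence $\tilde w\le\chi+Cr^{-1/4}$ on $\partial_rU$. Applying Lemma 3.1 with $\psi=\delta\chi$ and dividing by $\delta$, we obtain
$$
\tilde w\le\chi+C\big(r^{-1/4}+\delta^{-1}r^{-\alpha}+\delta^\gamma\big)\le\chi+Cr^{-\kappa}\quad\text{in }U .
$$
Since $\chi\le q/(1+q)$ for $|x|_a\ge2$, this shows that
$$
m(2r)-m(4r)\le\Big(\frac q{1+q}+Cr^{-\kappa}\Big)\big(m(r)-m(4r)\big).
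$$
For large $r$, rearranging gives the claim. ∎

**Proposition 4.3 (Sensitivity).** *For all $x\in\mathbb R^d$,*
$$
|\phi(x)-\phi'(x)|\le CY^{d+4}\,\xi_\varepsilon(x),\qquad \xi_\varepsilon(x):=\int_{1+|x|}^\infty s^{1-d}(1+\varepsilon s)^{-2}\,ds .
$$

*Proof.* By symmetry between $\omega$ and $\omega'$, it suffices to bound $w$ from above. Let $r_k:=2^kY$ and $D_k:=m(r_k)-m(r_{k+1})\ge0$. Let $k_1\ge0$ be the first index with $r_{k_1}>1/(L\varepsilon)$.

*Small scales.* On the set $\{|x|_a<2Y,\ w>m(2Y)\}$, we have $b:D^2w\ge-CY^2$ by (4.1). The maximum principle gives
$$
m(0)-m(2Y)\le CY^4, \tag{4.2}
$$
and in particular $D_0\le CY^4$.

*Intermediate scales.* Since $\sum_kr_k^{-\kappa}\le C$, Lemma 4.2 gives $D_k\le CY^4q^k=CY^{d+2}r_k^{2-d}$ for $k\le k_1$. For these indices, we have $1+\varepsilon r_k\le CY$. Hence
$$
D_k\le CY^{d+4}\,r_k^{2-d}(1+\varepsilon r_k)^{-2}. \tag{4.3}
$$

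*Large scales.* If $r\ge Y$ and $|x|_a\ge2r$, then $h=0$ and $w\le m(r)$ in $B_r(x)$. Comparison with a multiple of $\Theta(\cdot-x)$ gives
$$
m(2r)\le(1+c_0\varepsilon^2r^2)^{-1}m(r).
$$
It follows that $m(r_{k_1})\le CD_{k_1}$ and that $m(r_k)\le C2^{-d(k-k_1)}D_{k_1}$ for $k\ge k_1$. Thus $m(r_k)\to0$, and (4.3) holds for all $k$.

Now let $r_k\le|x|_a<r_{k+1}$. Then $1+|x|\le Cr_k$, so $w(x)\le\sum_{j\ge k}D_j\le CY^{d+4}\xi_\varepsilon(x)$. For $|x|_a<Y$, use the same sum with $k=0$ and add the bound (4.2), which is dominated by the right-hand side of (4.3) for $k=0$. ∎

**Theorem 4.4 (Optimal error estimate).** *Let Assumption 2.1 hold and let $M$ be regular. Then there is a constant $C$ such that*
$$
\big\|\varepsilon^2\phi^M_\varepsilon(x)-\bar F(M)\big\|_p\le Cp^{2d+9}\,\mathcal E(\varepsilon)
$$
*for all $\varepsilon\in(0,1/2]$, $p\ge2$, and $x\in\mathbb R^d$.*

*Proof.* Let $Z:=\phi(x)$, and let $Z^z$ be its value after resampling $\omega_z$. By stationarity and Proposition 4.3,
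$$
\|Z-Z^z\|_p\le Cp^{2d+8}\,\xi_\varepsilon(x-z).
$$
Enumerate $\mathbb Z^d$ as $z_1,z_2,\dots$, and reveal the $\omega_{z_j}$ one by one. The $j$th martingale difference of $Z$ is a conditional expectation of $Z-Z^{z_j}$. The inequalities of Burkholder and Minkowski therefore give
$$
\|Z-\mathbb EZ\|_p\le Cp\Big(\sum_z\|Z-Z^z\|_p^2\Big)^{1/2}\le Cp^{2d+9}\Big(\sum_z\xi_\varepsilon(x-z)^2\Big)^{1/2}.
$$
For $d\ge3$, we have $\xi_\varepsilon(y)\le C(1+|y|)^{2-d}(1+\varepsilon|y|)^{-2}$. For $d=2$, we have
$$
\xi_\varepsilon(y)\le C\log\Big(2+\frac1{\varepsilon(1+|y|)}\Big)(1+\varepsilon|y|)^{-2}.
$$
In all dimensions, it follows that $\sum_z\xi_\varepsilon(x-z)^2\le C\varepsilon^{-4}\mathcal E(\varepsilon)^2$.

It remains to estimate the mean. The function $x\mapsto\mathbb E\phi(x)$ is periodic, and its second derivatives are bounded by Proposition 3.3. Its oscillation is thus at most $C$. With $\lambda:=\varepsilon^2\mathbb E\phi(0)$, we obtain
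$$
\|\varepsilon^2\phi(x)-\lambda\|_p\le Cp^{2d+9}\mathcal E(\varepsilon)\quad\text{for all }x.
$$
Since $F(M+D^2\phi,\cdot)=\varepsilon^2\phi$, Lemma 2.5(ii) yields $|\bar F(M)-\lambda|\le C\mathcal E(\varepsilon)$. ∎

## 5. Operators covered by the main result

### 5.1. General Bellman operators

Without further assumptions, the convexity of $\bar F$ makes almost every point of every level surface regular.

**Theorem 5.1 (Generic regularity).** *Let Assumption 2.1 hold, let $\lambda\in\mathbb R$, and put $k:=d(d+1)/2-1$. The set $\{\bar F=\lambda\}$ is a $k$-dimensional Lipschitz graph, and its nonregular points form a set of Hausdorff dimension at most $k-1$.*

*Proof.* Let $\mathbb S_0\cong\mathbb R^k$ be the space of traceless matrices. For $P\in\mathbb S_0$, define $f(P)$ by $\bar F(P-f(P)I)=\lambda$. The function $f$ is Lipschitz by ellipticity. It is convex because $\{\bar F\le\lambda\}$ is convex.

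Let $M=P-f(P)I$, and let $a$ be a subgradient of $\bar F$ at $M$. The subgradient inequality shows that the convex function
$$
g(P'):=f(P+P')-f(P)-\frac{a:P'}{\operatorname{tr}a},\qquad P'\in\mathbb S_0,
$$
is nonnegative. If $a:H=0$ and $P'$ is the traceless part of $H$, then
$$
M+H=P+P'-f(P+P')I+g(P')I .
$$
Hence $\bar F(M+H)\le\lambda+d\Lambda\,g(P')$.

Fix $\gamma\in(0,1)$, and let $\mu:=\Delta f$, which is a nonnegative Radon measure. By the density theorem [1, Theorem 2.56], $\mathcal H^{k-1+\gamma}$-almost every $P$ satisfies $\mu(B_s(P))\le C_Ps^{k-1+\gamma}$ for all $s\le2$. For such a $P$, the mean of $g$ over the sphere of radius $s$ equals
$$
c\int_0^st^{1-k}\mu(B_t(P))\,dt\le Cs^{1+\gamma}.
$$
As $g$ is nonnegative and subharmonic, it follows that $g(P')\le C|P'|^{1+\gamma}$ for $|P'|\le1$. So $M$ is regular. Letting $\gamma\to0$ completes the proof. ∎

### 5.2. Operators with a Lipschitz derivative

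We now assume in addition that $F(\cdot,x)$ is differentiable, with
$$
|DF(N,x)-DF(N',x)|\le\Lambda|N-N'| . \tag{5.1}
$$
An example is the entropy-regularized Bellman operator $\log\sum_\nu\exp(A_\nu(x):N+f_\nu(x))$ with finitely many controls.

Comparing $DF$ with difference quotients of step $|x-y|^{1/2}$ shows that
$$
|DF(N,x)-DF(N,y)|\le C(1+|N|)|x-y|^{1/2}.
$$
By Proposition 3.3, the linearizations of $F$ along the solutions $\phi^N_\varepsilon$, $|N|\le K$, and along segments between them are therefore admissible fields $b$ with $\|b\|_{C^\sigma(B_{2R_0})}\le C\mathcal X^2$. For any such $b$, the Schauder estimate on balls of radius $\mathcal X^{-2/\sigma}$ gives
$$
\sup_\Box|D^2u|\le C\mathcal X^C\Big(\sup_{B_{2R_0}}|u|+\|b:D^2u\|_{C^\sigma(B_{2R_0})}\Big). \tag{5.2}
$$

We first prove that $\bar F$ is differentiable and then use amplification to obtain a rate.

**Lemma 5.2 (Differentiability).** *If (5.1) holds, then $\bar F$ is differentiable at $M$.*

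*Proof.* Put $b_\varepsilon:=DF(M+D^2\phi^M_\varepsilon,\cdot)$. By weak compactness and Mazur's lemma, there are convex combinations $b^{(n)}$ of the $b_\varepsilon$ with $\varepsilon\le1/n$ that converge almost everywhere to a stationary admissible field $b^\infty$. This field inherits the bound $\|b^\infty\|_{C^\sigma(B_{2R_0})}\le C\mathcal X^2$.

Fix $H\in\mathbb S$ with $|H|=1$. For $\mu\in(0,1)$, let $\chi_\mu$ be the unique bounded solution of
$$
\mu^2\chi_\mu-b^\infty:(H+D^2\chi_\mu)=0 .
$$
It is stationary and satisfies $|\mu^2\chi_\mu|\le C$. By (5.2), $\sup_\Box|D^2\chi_\mu|$ has finite moments of all orders. Estimate (KS) gives
$$
|\mu^2\chi_\mu(x)-\mu^2\chi_\mu(0)|\le C(\mu|x|)^\sigma .
$$
Hence any weak limit point of $\mu^2\chi_\mu(0)$ in $L^d(\mathbb P)$ for $\mu\to0$ is shift invariant. By ergodicity, it is a constant $\lambda$. Given $\eta>0$, Mazur's lemma now yields a finite convex combination $\chi$ of the $\chi_\mu$ with
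$$
\|b^\infty:(H+D^2\chi)-\lambda\|_*\le\eta .
$$

Write $b^{(n)}=\sum_j\vartheta_jb_{\varepsilon_j}$, and put $u:=\sum_j\vartheta_j\phi^M_{\varepsilon_j}+t\chi$ with $|t|\le1$. By convexity and (5.1),
$$
F(M+tH+D^2u,\cdot)\le\sum_j\vartheta_j\varepsilon_j^2\phi^M_{\varepsilon_j}+t\,b^{(n)}:(H+D^2\chi)+\tfrac\Lambda2t^2|H+D^2\chi|^2 .
$$
Apply Lemma 2.5(ii) and let $n\to\infty$. By Lemma 2.4 and dominated convergence,
$$
\bar F(M+tH)\le\bar F(M)+t\lambda+C\eta|t|+C_\chi t^2 .
$$
Since $t$ may have either sign and $\eta$ is arbitrary, the directional derivatives satisfy $\bar F'(M;H)+\bar F'(M;-H)\le0$. For a convex function, this implies differentiability. ∎

**Lemma 5.3 (Dependence on the matrix).** *If (5.1) holds, then there is an $h_0\in(0,1]$ such that, for all $|H|\le h_0$, the function $w:=\phi^{M+H}_\varepsilon-\phi^M_\varepsilon+\frac12x\cdot Hx$ satisfies*
$$
\sup_\Box|D^2w|\le C\mathcal X^C\varepsilon^{-\alpha}|H| .
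$$

*Proof.* Let $H\ne0$ and $a:=D\bar F(M)$. We have $b:D^2w=f$ with $f:=\varepsilon^2(\phi^{M+H}_\varepsilon-\phi^M_\varepsilon)$. By (2.2), we have $\|f\|_{C^\sigma}\le C|H|$ on unit balls and $\operatorname{exc}(w,r)\le C|H|$ for $r\ge1/\varepsilon$. We claim that, for a sufficiently large constant $C_2$,
$$
\mathcal X\le r\le1/\varepsilon,\quad A\ge C_2|H|,\quad \operatorname{exc}(w,r)\le A\qquad\Longrightarrow\qquad \operatorname{exc}(w,\theta r)\le\theta^{-\alpha}A . \tag{5.3}
$$
Iterating (5.3) gives $\operatorname{exc}(w,\mathcal X)\le C\varepsilon^{-\alpha}|H|$, and the lemma then follows from (5.2).

To prove (5.3), choose an affine $l$ such that $\tilde w:=A^{-1}(w-l)_r$ satisfies $|\tilde w|\le1$ in $B_1$. Lemma 3.2, with $G(N):=a:N$, yields a function $\psi$. Let $\delta\in(0,\tau]$ and $t:=\delta/A$. We amplify at both ends of the segment:
$$
u_+:=\phi^{M+H}_\varepsilon-l_++t(w-l),\qquad u_-:=\phi^M_\varepsilon-l_--t(w-l).
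$$
Here, $l_\pm$ are the affine approximations on $B_r$ from Proposition 3.3. Put $N_+:=M+H$ and $N_-:=M$. By (2.3) and Lemma 2.4(ii),
$$
F(N_\pm+D^2u_\pm,x)\ge\bar F(N_\pm)-Cr^{-\beta}-C\delta/C_2\quad\text{in }B_r .
$$
Since $a:D^2\psi=0$ and $|D^2\psi|\le1/\tau$, Lemma 5.2 gives
$$
\bar F(N_\pm\pm\delta D^2\psi)\le\bar F(N_\pm)+Ch_0+o(\delta),
$$
where $o(\delta)$ is deterministic. Apply Lemma 3.1 to $u_\pm$ and $\pm\delta\psi$ in $U=B_\rho$, and divide by $\delta$. We find
$$
|\tilde w-\psi|\le\tfrac14\theta^{2-\alpha}+C\Big(\frac{o(\delta)}\delta+\frac1{C_2}+\frac{h_0+r^{-\alpha}}\delta\Big)\quad\text{in }B_\rho .
$$
Choose first $\delta$ small, then $C_2$ large and $h_0$ small, and finally $r$ large. Then the right-hand side is at most $\frac12\theta^{2-\alpha}$. Hence $\operatorname{exc}(\tilde w,\theta)\le\theta^{-\alpha}$, which is (5.3). ∎

**Theorem 5.4 (Regularity of all matrices).** *If Assumption 2.1 and (5.1) hold, then every $M\in\mathbb S$ is regular with $\gamma=1/2$. In particular, the estimate of Theorem 4.4 holds for every $M$.*

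*Proof.* Let $|H|\le h_0$, and let $w_\pm$ be the functions from Lemma 5.3 for $\pm H$. Put
$$
u:=\phi^{M+H}_\varepsilon+\phi^{M-H}_\varepsilon-2\phi^M_\varepsilon,\qquad \lambda:=\bar F(M+H)+\bar F(M-H)-2\bar F(M).
$$
Expand $F$ around $M+D^2\phi^M_\varepsilon$ and use (5.1). With $b_\varepsilon$ as in the proof of Lemma 5.2, this gives
$$
b_\varepsilon:D^2u\ge\varepsilon^2u-\tfrac\Lambda2\big(|D^2w_+|^2+|D^2w_-|^2\big).
$$
Lemma 2.4 shows that $\|\varepsilon^2u-\lambda\|_*\le C\varepsilon^\beta$. By Lemmas 2.5(i) and 5.3,
$$
\lambda\le C\big(\varepsilon^\beta+\varepsilon^{-2\alpha}|H|^2\big).
$$
For small $H$, choose $\varepsilon^\beta=|H|^{3/2}$. Since $2\alpha=\beta/3$, we obtain $\lambda\le C|H|^{3/2}$.

If $D\bar F(M):H=0$, then $\bar F(M-H)\ge\bar F(M)$ by convexity, and so $\bar F(M+H)\le\bar F(M)+C|H|^{3/2}$. As $\bar F$ is Lipschitz, this bound extends to all such $H$ with $|H|\le1$. ∎

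## 6. Stationary correctors and sharpness of the estimates

In high dimensions, Theorem 4.4 allows us to remove the discount.

**Corollary 6.1 (Stationary correctors).** *Let Assumption 2.1 hold, let $d\ge5$, and let $M$ be regular. Then there is a stationary field $\phi\in C^2(\mathbb R^d)$ with $\sup_x\|\phi(x)\|_p<\infty$ for all $p<\infty$ such that, almost surely,*
$$
F(M+D^2\phi,x)=\bar F(M)\quad\text{in }\mathbb R^d .
$$

*Proof.* Put $\tilde\phi_\varepsilon:=\phi^M_\varepsilon-\varepsilon^{-2}\bar F(M)$. By Theorem 4.4 and Proposition 3.3, all moments of $\sup_\Box|\tilde\phi_\varepsilon|$ are bounded uniformly in $\varepsilon$. Stationarity then gives $\mathbb E\sup_{B_R}|\tilde\phi_\varepsilon|\le CR^{\sigma/2}$ for $R\ge1$.

We have $b:D^2(\tilde\phi_\varepsilon-\tilde\phi_\mu)=\varepsilon^2\tilde\phi_\varepsilon-\mu^2\tilde\phi_\mu$. For $1\le s\le R$, estimate (KS) thus yields
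$$
\mathbb E\operatorname*{osc}_{B_s}(\tilde\phi_\varepsilon-\tilde\phi_\mu)\le Cs^\sigma\big(R^{-\sigma/2}+R^2(\varepsilon^2+\mu^2)\big).
$$
Letting $\varepsilon,\mu\to0$ and then $R\to\infty$, we see that $\tilde\phi_\varepsilon-\tilde\phi_\varepsilon(0)$ converges locally uniformly in the mean.

Along a subsequence, this convergence is almost sure, and $\tilde\phi_\varepsilon(0)$ converges weakly in $L^2(\mathbb P)$. Let $\phi$ be the sum of the two limits. Each $\phi(x)$ is the weak limit of $\tilde\phi_\varepsilon(x)$, so $\phi$ is stationary and has the stated moments. The equation is invariant under the addition of constants. It therefore passes to the limit by the stability of viscosity solutions, and (EK) gives $\phi\in C^2$. ∎

The order in Theorem 4.4 cannot be improved in any dimension. Let
$$
F(N,x):=\operatorname{tr}N+\sum_z\omega_z\,\varrho(x-z),
$$
with independent symmetric signs $\omega_z$ and a nonzero function $0\le\varrho\in C_c^\infty(B_1)$. Let $G_\varepsilon$ be the Green function of $\varepsilon^2-\Delta$. Then
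$$
\operatorname{Var}\phi^M_\varepsilon(0)=\sum_z(G_\varepsilon*\varrho)(z)^2\ge c\sum_{|z|\le1/\varepsilon}(1+|z|)^{4-2d}\ge c\,\varepsilon^{-4}\mathcal E(\varepsilon)^2 .
$$

Three questions are left open. First, for nonsmooth $F$, we do not know the order of the error at the exceptional matrices of Theorem 5.1. At a corner of a level surface, the linear operator $a:D^2$ in Lemma 4.2 has to be replaced by a nonlinear one, whose fundamental solution decays differently. Second, our estimates concern the cell problem at a fixed $M$. Optimal rates for boundary value problems would also require uniform control of the dependence on $M$. Third, inequality (2.3) fails for Isaacs operators, and our argument says nothing about equations that are neither convex nor concave.
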